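Claude

*Autonomous unpublished manuscript*

# The Characteristic Exponents of Semi-Dispersing Billiards and of Hard Disks in a Convex Polygon

**Abstract.** We determine the neutral space, which is the obstruction to hyperbolicity, for almost every orbit of an arbitrary smooth semi-dispersing billiard. We then prove that the gas of $N\ge2$ hard disks of a common radius, confined to any convex polygon, has all relevant characteristic (Lyapunov) exponents nonzero almost everywhere. There is no restriction on the number of disks, their masses, the density, or the angles of the polygon.

## 1. Introduction

Sinai's work [Sin(1970)] began the rigorous study of the instability of the hard ball gas. We consider this gas in a vessel with reflecting walls. Let $\Omega\subset\mathbb R^\nu$, $\nu\ge2$, be a bounded convex polytope. In it move $N\ge2$ balls of radius $r>0$ and masses $m_1,\dots,m_N>0$, colliding elastically with one another and with $\partial\Omega$. Their centers lie in a convex polytope $\Omega_r$, and the configuration space

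$$\mathbf Q=\{q\in\Omega_r^N\mid |q_i-q_j|\ge2r\ \text{ for } i\ne j\}$$

is assumed to have interior points. Three features of the model should be kept in mind:

(1) With the inner product $\sum m_i\langle v_i,v_i'\rangle$, the motion is a semi-dispersing billiard in $\mathbf Q$.

(2) The total momentum is not conserved.

(3) A general vessel cannot be unfolded to a torus. The reflections in its sides typically generate an infinite group of directions.

A flow is *completely hyperbolic* if, almost everywhere on an energy surface, its only zero exponent is that of the flow direction.

**Problem.** *Is the hard ball gas in a vessel completely hyperbolic? More generally, which orbits of a semi-dispersing billiard are hyperbolic?*

The closest earlier results are the following.

**Proposition 1** ([Sim(2002)], after [S-Sz(1999)]). *Every hard ball system on the standard flat torus is completely hyperbolic. So is every "transverse" billiard on a torus with spherical cylinders as scatterers.*

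**Proposition 2** ([Sim(1999)]). *The system of two equal balls in a rectangular box is completely hyperbolic and ergodic.*

**Proposition 3** ([B-T(2004)]). *The same holds for two equal disks in the square, the equilateral triangle, and the right triangles with an angle of $45^\circ$ or $30^\circ$.*

Ergodicity on the torus was completed in [Sim(2013)]. The paper [B-L-P-S(1992)] treats any number of disks held in separate cells by dispersing walls. For a single particle in an irrational triangle, ergodicity was recently proved in [OAI(2026)]. We know of no hyperbolicity theorem in a general polygon, even for two disks.

To state our first result, consider an orbit of any semi-dispersing billiard of dimension $d$. To each collision at which the wall has nonzero curvature, attach the space spanned by the normal and the principal directions of nonzero curvature. Carry these spaces back to time zero by the intervening reflections. Join two of them if they are not orthogonal. The spans $B_1,\dots,B_m$ of the connected classes are the *blocks* of the orbit, and

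$$\mathbb R^d=B_0\oplus B_1\oplus\dots\oplus B_m$$

is an orthogonal sum, which defines $B_0$. We write $P_B$ for the orthogonal projection onto $B$.

**Theorem 1.** *In every semi-dispersing billiard with $C^\infty$ walls, the neutral space of almost every phase point $x=(q,v)$ is*

$$\mathcal N_x=B_0\oplus\mathbb RP_{B_1}v\oplus\dots\oplus\mathbb RP_{B_m}v .$$

Thus a product structure along the orbit is the only cause of degeneracy on a set of positive measure. This is a billiard counterpart of the rank rigidity of Ballmann [B(1985)] and Burns–Spatzier [B-S(1987)].

**Corollary.** *A bounded semi-dispersing table in $\mathbb R^d$, $d\ge2$, is completely hyperbolic if at least $(d-1)/2$ principal curvatures are nonzero at almost every boundary point.*

The *collision graph* of an orbit of the gas joins two balls if they ever collide.

**Theorem 2.** *For $\nu=2$, the hard disk gas is completely hyperbolic for every convex polygon $\Omega$ and all $N,r,m_1,\dots,m_N$. For $\nu\ge3$, almost every orbit with a connected collision graph has only one zero exponent.*

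The guiding idea comes from Simányi's paper on falling balls [Sim(1996)]. There a neutral vector produces a function of time that is both linear and bounded. Its slope must vanish, and this is a condition of measure zero because the neutral space depends only on the symbolic collision sequence. With curved walls that last fact is false. We therefore apply the argument to the *derivative* of the neutral space, which produces a convex and recurrent function of time. This shows that the neutral space does not depend on the position. For the gas, the blocks then turn out to be determined by the symbolic sequence.

The Appendix adapts a second idea, taken from [OAI(2026)]: an $L^2$ energy estimate can produce invariance in a transversal direction in spite of corner singularities. That estimate is related to the velocity averaging of [G-L-P-S(1988)].

**Remark.** We do not prove ergodicity. For $\nu\ge3$ we also do not prove that the collision graph is almost surely connected.

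## 2. Prerequisites

*Semi-dispersing billiards*

Let $\mathbf Q$ be a compact domain in $\mathbb R^d$ or in a flat torus, bounded by finitely many $C^\infty$ walls. Let $n$ be the inward unit normal. We assume that the shape operator $W=dn$ on $n^\perp$ is positive semidefinite. It is convenient to allow all speeds, so the flow $S^t$ acts on $\mathbf M=\mathbf Q\times(\mathbb R^d\setminus\{0\})$ and preserves Lebesgue measure.

An orbit is *regular* if it is defined for all time, with locally finitely many collisions, each transversal and with a single wall. Almost every orbit is regular [C-F-S(1982), Chapter 6]. A collision applies the reflection $R=I-2nn^*$ to the velocity. We denote by $U_t$ the product of these reflections between times $0$ and $t$, so that $v(t)=U_tv$.

At a collision with incoming velocity $v$, put

$$\alpha(w)=\frac{\langle w,n\rangle}{\langle v,n\rangle},\qquad \Gamma w=w-\alpha(w)v,\qquad K=-2\langle v,n\rangle\,\Gamma^*W\Gamma\ge0. \tag{2.1}$$

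If the collision point moves by $b\in n^\perp$, then $\delta n=Wb$, and

$$A_b:=R\,\delta R=2(n\,\delta n^*-\delta n\,n^*),\qquad A_bv=Kb. \tag{2.2}$$

If $Kw=0$, then $\Gamma w$ is orthogonal to both $n$ and $\delta n$. Hence

$$A_bw=\alpha(w)Kb\qquad(Kw=0). \tag{2.3}$$

The linearized collision is $(\delta q,\delta v)\mapsto(R\delta q,R(\delta v+K\delta q))$.

*The neutral space and the blocks*

Following [S-Ch(1987)], the *neutral space* $\mathcal N_x$ consists of the vectors $w$ such that $KU_{t-0}w=0$ at every collision time $t\in\mathbb R$. It contains $v$, and $\mathcal N_{S^tx}=U_t\mathcal N_x$.

We use the classical criterion that, in a bounded table in $\mathbb R^d$, *almost every point with $\mathcal N_x=\mathbb Rv$ has only one zero exponent on its energy surface.* Indeed, by recurrence the forward orbit of such a point already has this neutral space. The cone $\langle\delta q,\delta v\rangle\ge0$ is then eventually strictly invariant, and Theorem 5.1 of [W(1985)] applies.

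At a collision with $W\ne0$, put $L=\mathbb Rn\oplus\operatorname{im}W$. Then $RL=L$, and

$$Kw=0\iff P_Lw\in\mathbb RP_Lv. \tag{2.4}$$

The blocks are formed from the spaces $U_t^{-1}L$. We need the following result of Simányi and Szász ([S-Sz(2000), Section 3]; see also [Sim(2002), Proposition 2.2.3]).

**Transitivity Theorem.** *Let $L_1,\dots,L_k$ be subspaces of dimension at least two in a Euclidean space $B$. Suppose that there is no nontrivial orthogonal splitting $B=B'\oplus B''$ with every $L_i$ contained in $B'$ or in $B''$. Then the group generated by the rotation groups $SO(L_i)$ is transitive on the unit sphere of $B$.*

*Differentiation on a set of positive measure*

For a measurable set $E$, let $E^*$ consist of those points of $E$ whose every neighborhood meets $E$ in positive measure. The set $E\setminus E^*$ is null.

**Lemma 2.5.** *If a smooth function $h$ vanishes almost everywhere on $E$ near $x\in E^*$, then its Taylor series at $x$ is zero.*

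**Proof.** The set $\{h=0,\ dh\ne0\}$ is null. By induction, every derivative of $h$ vanishes almost everywhere on $E$ near $x$. By continuity it vanishes at $x$. $\square$

Let $\mathbf M_k$ be the set of regular interior points with $\dim\mathcal N_x=k$, and put $\mathbf M^*=\bigcup_k\mathbf M_k^*$. This set has full measure and is invariant, apart from collision moments.

Let $\Pi(x)$ be the orthogonal projection onto $\mathcal N_x$. Given $x\in\mathbf M_k$, choose $T$ so large that $\mathcal N_x$ is the kernel of

$$\sum_{|t_l|<T}U_{t_l-0}^*K_lU_{t_l-0},$$

where the $t_l$ are the collision times and $\pm T$ are not among them. This matrix is smooth near $x$. Its spectral projection for the $k$ smallest eigenvalues is smooth near $x$ and coincides with $\Pi$ on $\mathbf M_k$.

By Lemma 2.5, $\Pi$ therefore has a well-defined Taylor series at each point of $\mathbf M^*$. Smooth identities satisfied by $\Pi$ almost everywhere may be differentiated there any number of times.

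## 3. The Splitting of the Neutral Space

### (Proof of Theorem 1)

**Main Lemma 3.1.** *We have $\partial_q\Pi=0$ almost everywhere.*

**Proof.** Fix $x\in\mathbf M^*$ and $w\in\mathcal N_x$. For noncollision times $t$, define matrices $H(t)$ and $Z(t)$ by

$$H(t)a+Z(t)b=U_t^{-1}\,D\Pi(S^tx)[U_ta,U_tb]\;U_tw .$$

Since $\Pi(D\Pi)\Pi=0$, both take values in $\mathcal N_x^\perp$. During free flight $\Pi(q+tv,v)=\Pi(q,v)$. Differentiating this identity gives

$$\dot H=0,\qquad \dot Z=-H,\qquad Hv=0. \tag{3.2}$$

**Lemma 3.3.** *At a collision, with $K$ and $\alpha=\alpha(w)$ carried back to time zero,*

$$Z^+=Z^-,\qquad H^+=H^--(Z-\alpha I)K,\qquad K(Z-\alpha I)=0 .$$

**Proof of Lemma 3.3.** We may place time zero just before the collision. Extend the smooth representatives of $\Pi$ before and after the collision by free flight, and call them $\Pi^-$ and $\Pi^+$. For $q$ on the wall, the identities

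$$\Pi^+(q,R_qv)=R_q\Pi^-(q,v)R_q,\qquad K(q,v)\Pi^-(q,v)=0 \tag{3.4}$$

hold to infinite order at the collision point.

Put $\tilde w=\Pi^-(q,v)w$ and vary $(q,v)$ by $(b,\delta v)$, where $b\perp n$. The outgoing point varies by $(b,R(\delta v+Kb))$. Differentiating $\Pi^+R_q\tilde w=R_q\tilde w$ gives

$$R(\delta\Pi^+)Rw=(I-\Pi^-)(\delta\tilde w+A_bw).$$

By (2.3), and because $\operatorname{im}K\perp\mathcal N_x$, this reads

$$H^+b+Z^+(\delta v+Kb)=H^-b+Z^-\delta v+\alpha Kb .$$

Since $H^\pm v=Kv=0$, the same equation holds for all $b\in\mathbb R^d$. This proves the first two assertions.

Next, differentiate $W\Gamma\tilde w=0$ with respect to $v$, keeping $q$, and hence $W$, fixed. The variation of $\Gamma\tilde w$ lies in $n^\perp$ and differs from $Z\delta v-\alpha\,\delta v$ by a multiple of $v$. It therefore equals $\Gamma(Z-\alpha I)\delta v$. So $W\Gamma(Z-\alpha I)=0$, which gives the third assertion. $\square$

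**Sublemma 3.5.** *The function $F(t)=\frac12\operatorname{tr}Z(t)^*Z(t)$ is convex, and $\ddot F=\operatorname{tr}H^*H$ between collisions.*

**Proof.** The formula follows from (3.2). At a collision $F$ is continuous. With $Y=Z-\alpha I$, the jump of $\dot F=-\operatorname{tr}Z^*H$ is

$$\operatorname{tr}(Z^*YK)=\operatorname{tr}(YKY^*)+\alpha\operatorname{tr}(KY)=\operatorname{tr}(YKY^*)\ge0. \qquad\square$$

*Finishing the Proof of Main Lemma 3.1*

Sum $F$ over an orthonormal basis of $\mathcal N_x$. The result is $\Phi(S^tx)$, where $\Phi=\frac14\|\partial_v\Pi\|^2$ is a finite measurable function on $\mathbf M^*$. By Poincaré recurrence, for almost every $x$ it is bounded along sequences of times tending to $+\infty$ and to $-\infty$. A convex function with this property is constant. Hence $H=0$ for every $w\in\mathcal N_x$.

Each derivative of $\Pi$ is symmetric and maps $\mathcal N_x^\perp$ into $\mathcal N_x$. It is therefore zero once it vanishes on $\mathcal N_x$. $\square$

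By Lemma 2.5, the Taylor series of $\Pi$ at $x=(q,v)\in\mathbf M^*$ now involves only the velocity. Denote it by $\pi(u)$, a formal power series in $u-v$. Let $\mathfrak g_x$ be the space of antisymmetric matrices $A$ satisfying the formal identities

$$D\pi(u)[Au]=A\pi(u)-\pi(u)A,\qquad \pi(u)Au=0. \tag{3.6}$$

**Lemma 3.7.** *The space $\mathfrak g_x$ is a Lie algebra. It contains $\mathfrak{so}(U_t^{-1}L)$ for every collision with $W\neq0$.*

**Proof.** Let $\xi_A$ denote differentiation along the vector field $Au$. For $A,A'\in\mathfrak g_x$ we have

$$[\xi_A,\xi_{A'}]=-\xi_{[A,A']},\qquad [\xi_A,\xi_{A'}]\pi=-[[A,A'],\pi],$$

and

$$0=\xi_A(\pi A'u)=(A\pi-\pi A)A'u+\pi A'Au=-\pi[A,A']u .$$

So $[A,A']\in\mathfrak g_x$.

Free flight does not change $\pi$. At a collision, (3.4) becomes

$$\pi^+(R_qu)=R_q\pi^-(u)R_q,$$

a formal identity in both $q$ and $u$. With $q$ fixed it gives $\mathfrak g^+=R\mathfrak g^-R$, and hence $\mathfrak g_{S^tx}=U_t\mathfrak g_xU_t^{-1}$. Differentiating it in $q$ along $b$ gives the first identity of (3.6) for $\pi^-$ and $A=A_b$. The second follows from $A_bu=K(q,u)b$ and $\pi^-K=0$.

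By (2.2), the matrices $A_b$ are the infinitesimal rotations in the planes spanned by $n$ and a vector of $\operatorname{im}W$. These generate $\mathfrak{so}(L)$. $\square$

**Proof of Theorem 1.** Let $B$ be a block of $x\in\mathbf M^*$. It is spanned by finitely many spaces $U_t^{-1}L$ with a connected graph of nonorthogonality. By Lemma 3.7 and the Transitivity Theorem,

$$\mathfrak g_xv\supset B\cap v^\perp .$$

By (3.6), $\mathfrak g_xv\perp\mathcal N_x$. Also $P_Bv\ne0$, since collisions are transversal. Hence $P_Bw\in\mathbb RP_Bv$ for every $w\in\mathcal N_x$. The opposite inclusion follows from (2.4). $\square$

**Proof of the Corollary.** On almost every orbit all the spaces $L$ have dimension greater than $d/2$, so there is just one block $B_1$. By induction over the collisions, all normals $n_l$ lie in $B_1$, and all reflections fix $B_0$ pointwise.

If $z$ is orthogonal to all the $n_l$, then $\langle q(t),z\rangle$ is linear and bounded, so $z\perp v$. Thus $v$ lies in the span of the $n_l$. By Theorem 1, $\Theta=\Pi-vv^*/|v|^2$ is the projection onto $B_0$, and $\Theta n_l=\Theta v=0$ almost everywhere.

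Let $w\in B_0$ and make the variation $(\delta q,\delta v)=(0,w)$. At time $t$ it becomes $(tw,w)$, so $\delta n_l=0$ for all $l$. Hence $(\delta\Theta)n_l=0$, and therefore $(\delta\Theta)v=0$. Differentiating $\Theta v=0$ now gives $w=\Theta w=0$. So $\mathcal N_x=\mathbb Rv$. $\square$

## 4. The Blocks of the Hard Ball Gas

### (Proof of Theorem 2)

Now $d=\nu N$. Let $E_i\subset\mathbb R^d$ be the coordinate space of ball $i$. There is a flat wall for each ball and each facet of $\Omega_r$. There is also a cylindrical wall for each pair $(i,j)$, whose space $L$ is

$$L_{ij}=\{w\mid w_i=w_j\}^\perp=\{z\in E_i\oplus E_j\mid m_iz_i+m_jz_j=0\}.$$

The reflections of the flat walls generate a countable group of matrices $G=\operatorname{diag}(g_1,\dots,g_N)$ with $g_i\in O(\nu)$. Let $\mathcal B$ be the countable family of nonzero proper subspaces spanned by spaces of the forms $GL_{ij}$ and $E_i$.

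**Lemma 4.1.** *The blocks of a regular orbit are determined by its symbolic collision sequence. Each belongs to $\mathcal B$ or equals $\mathbb R^d$.*

**Proof.** Let $G_t$ be the product of only the flat reflections between times $0$ and $t$. Compare the two families $U_t^{-1}L_{ij}$ and $G_t^{-1}L_{ij}$, indexed by the pair collisions. The matrix $G_t^{-1}U_t$ is a product of reflections whose normals lie in members of the first family. It is equally such a product for the second family. It therefore preserves the blocks of both families, while mapping the member of the first family at time $t$ to that of the second. Hence the two families have the same blocks. $\square$

We call a subspace $B\in\mathcal B$ a *label*, and write $v_1=P_{B^\perp}v$ and $v_2=P_Bv$. From here on, $v_1$ and $v_2$ always denote these projections. Labels are transported by $B(t)=U_tB$.

**Definition 4.2.** A wall is *compatible* with $B$ if it is flat, or if it is the wall $(i,j)$ and either $L_{ij}\subset B$ or $L_{ij}\perp B$. A triple $(q,v,B)$ is *split* if the orbit of $(q,v)$ is regular and every wall it hits is compatible with the current label.

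A compatible pair collision leaves the label unchanged. On triples we use the product $\lambda$ of Lebesgue measure and counting measure. The next statement is proved in the Appendix.

**Proposition 4.3.** *Let $\mathcal A$ be a flow-invariant Borel set of split triples with $|v|\le1$, having at most $d$ labels over each $(q,v)$. Let $a_1a_2\ne0$. Then $(q,a_1v_1+a_2v_2,B)$ is split for almost every $(q,v,B)\in\mathcal A$.*

A *cluster* is a connected component $C$ of the collision graph. Put $E_C=\bigoplus_{i\in C}E_i$.

**Main Lemma 4.4.** *For almost every orbit, the blocks are exactly the spaces $E_C$ of the clusters with at least two balls.*

**Proof.** By scaling we may assume $|v|\le1$. Let $\mathcal A$ consist of the triples in which $B\ne\mathbb R^d$ is a block of the regular point $(q,v)$. Proposition 4.3 applies to it. For almost every triple, its conclusion holds at all rational times of the orbit and for all $(a_1,a_2)=(1,\delta)$ with rational $\delta>0$.

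Consider a collision $(i,j)$ of such an orbit with $L_{ij}\subset B$, and take it as time zero. The vector $w=P_{B^\perp}v$ has $w_i=w_j=:e$. We claim that $E_i\subset B$.

Suppose not. There are countably many labels, and almost every orbit avoids any given null set of collision data. We may therefore assume that $e\ne0$. We may also assume that, when $q_i$ and $q_j$ are both translated with velocity $e$, the first contact with $\partial\Omega_r$ involves one center and one facet. Say that ball $i$ reaches a facet with inward normal $\mathbf n$ at time $t_1$.

If the two centers moved as free billiard particles with initial velocity $e$, their relative position at time $t_1+s$, for small $s>0$, would be

$$(q_j-q_i)-2s\,|\langle e,\mathbf n\rangle|\,\mathbf n. \tag{4.5}$$

By the convexity of $\Omega_r$ we have $\langle q_j-q_i,\mathbf n\rangle>0$. So the vector (4.5) is shorter than $2r$.

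We now approximate this impossible motion by true orbits. Start at a rational time just after the collision, with velocity $v_1+\delta v_2$. This orbit is split, and its velocity is $w(t)+O(\delta)$, where $w(t)\in B(t)^\perp$ is the transport of $w$.

Its label $B(t)$ contains $G_tL_{ij}$. This space is not orthogonal to $L_{ik}$ or $L_{jk}$ for any third ball $k$. As long as $i$ and $j$ together have made at most one flat reflection, it is not orthogonal to $L_{ij}$ either, because then $g_i/m_i+g_j/m_j\ne0$. During that period, compatibility forces $L\subset B(t)$ at every pair collision involving $i$ or $j$. Such a collision does not change $w(t)$.

Consequently $w_i(t)$ and $w_j(t)$ change only by flat reflections during that period. Let $\delta$ and the starting time tend to zero. The paths of the two centers then converge, up to time $t_1+s$, to the free billiard paths above. This contradicts $|q_i-q_j|\ge2r$ and proves the claim.

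Together with $L_{ij}\subset B$, the claim gives $E_i\oplus E_j\subset B$. These inclusions persist for all time. Hence every pair collision involving $i$ or $j$ belongs to the block $B$, and by repetition $B\supset E_C$ for their cluster $C$. Collisions in different clusters have orthogonal spaces, so $B=E_C$.

Finally, a block equal to $\mathbb R^d$ can occur only when there is a single cluster. $\square$

Main Lemma 4.4 and Theorem 1 give $\mathcal N_x=\mathbb Rv$ for almost every orbit with a connected collision graph, in any dimension. It remains to prove the following.

**Lemma 4.6.** *If $\nu=2$, then the collision graph of almost every orbit is connected.*

**Proof.** *Step 1. Almost surely, the inward normals of the sides hit by a cluster $C$ do not lie in a closed half-plane.*

Otherwise there is a vector $e\ne0$ with $\langle\mathbf n,e\rangle\ge0$ for all these normals. We choose $e$ to depend only on the set of sides. The function $\sum_{i\in C}m_i\langle q_i(t),e\rangle$ is convex and bounded on $\mathbb R$, so its slope vanishes. This places the initial velocity in one of finitely many hyperplanes. (This is the argument of [Sim(1996)] in its original form.)

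*Step 2. Almost surely, balls $i$ and $j$ in different clusters satisfy*

$$|q_i(s)-q_j(t)|\ge2r\qquad\text{for all } s,t\in\mathbb R. \tag{4.7}$$

Fix a nonempty proper set $C$ of balls. Apply Proposition 4.3 to all split triples with label $E_C$ and $|v|\le1$. At time one of the rescaled orbit, the balls of $C$ are at their original positions of time $a_2$, and the others are at those of time $a_1$. Rational $a_1,a_2$ and continuity give (4.7).

*Step 3.* Suppose that $C$ and $C'$ are different clusters. Let $T_C\subset\Omega$ be the union of

- the paths of the centers of the disks in $C$,
- the segments joining their centers at mutual collisions,
- the radii to their contact points with $\partial\Omega$.

This set is path connected. Define $T_{C'}$ in the same way.

These two sets are disjoint. Indeed, by (4.7), a common point would be the midpoint of center positions $c$ of $C$ and $c'$ of $C'$, with $|c-c'|=2r$. As a point of $T_C$ it would be a contact point, so $c'$ would be either another center position of $C$ or a point outside $\Omega$. Both are impossible.

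Disjoint paths in a closed disk cannot join interlacing pairs of boundary points. Choose, for each of the two clusters, one contact point on every side that it hits. The two resulting finite sets then lie in disjoint arcs of $\partial\Omega$. The normal of a convex polygon turns monotonically through $2\pi$, so along one of these arcs it turns by at most $\pi$. This contradicts Step 1. $\square$

This completes the proof of Theorem 2. $\square$

## APPENDIX

### Changing the Speeds of the Blocks

We prove Proposition 4.3. Constants $C$ depend only on the gas, and norms are those of $L^2(\lambda)$.

*The leaves*

For a triple $\sigma=(q,v,B)$ with $v_1,v_2\ne0$, consider the plane $q+a_1v_1+a_2v_2$, with coordinates $a=(a_1,a_2)$. Where this plane crosses a compatible wall transversally, the intersection is a straight line along which $n$ is constant. For a cylinder this holds because $P_Lv_1=0$ or $P_Lv_2=0$. We continue the plane across that line by applying $R$ to $v$ and $B$. We do not continue it at incompatible walls, at tangencies, or at points of several walls.

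The triples are thereby partitioned into *leaves*. These are surfaces whose coordinate changes are translations. Let $\tau_a$ be displacement along the straight segment $a$ in a leaf, where that segment exists. It follows the billiard orbit with velocity $a_1v_1+a_2v_2$ for unit time.

If $a_1a_2\ne0$, the map $v\mapsto a_1v_1+a_2v_2$ conjugates $\tau_a$ to the time-one billiard map, with the label transported. Its determinant depends only on $a$ and $\dim B$. Hence $\tau_a$ preserves $\lambda$ between its domain and its range.

Put $\mathbf x=(1,1)$ and $\mathbf y=(1,-1)$, and let $X$ and $Y$ be the corresponding derivatives along leaves. The function $f=\mathbf 1_{\mathcal A}$ lies in $L^2$ and is constant in the direction $\mathbf x$. The main task is to prove the same for $\mathbf y$.

**Lemma A.1.** *Let $T\ge1$ and $\epsilon>0$. The triples $\sigma\in\mathcal A$ for which $\tau_{t\mathbf x+s\mathbf y}\sigma$ is undefined for some $|t|\le T$, $|s|\le\epsilon$ have measure at most $C\epsilon T$.*

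**Proof.** We may assume $\epsilon\le1$. Regard the walls as complete hyperplanes and cylinders. Discard the orbits for which one of the following happens:

(i) at some $|t|\le T$, the point $q(t)$ is within $\epsilon$ of two different walls;

(ii) $q(T)$ or $q(-T)$ is within $\epsilon$ of a wall;

(iii) at some $|t|\le T$, two freely moving balls pass their closest approach, with $q(t)$ within $\epsilon$ of their wall.

Any two walls are transversal or disjoint, so their $\epsilon$-neighborhoods meet in $\mathbf Q$ in volume $O(\epsilon^2)$. Sampling time with step $\epsilon$ bounds the measure of (i) by $C\epsilon T$. The measure of (ii) is $O(\epsilon)$. For fixed $v$, event (iii) is the crossing of a piece of a hyperplane of area $O(\epsilon)$, so its flux is $O(\epsilon)$ per unit time.

On a remaining orbit, suppose that $q(t)$ is within $\epsilon$ of a cylinder. The maximal time interval around $t$ with this property lies inside $(-T,T)$ and contains no collision with another wall. By (iii) it contains a collision with this cylinder, which is therefore compatible. Moreover $P_L(v_1-v_2)=\pm P_Lv$, so motion in the direction $\mathbf y$ can meet this cylinder only transversally.

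Thus every $\mathbf y$-segment of parameter length $\epsilon$ issuing from the orbit meets at most one wall, and can be continued across it. These segments fill the required parallelogram. $\square$

**Lemma A.2.** *There are functions $u$ converging to $f$ in $L^2$ such that $\|Xu\|\to0$ and $\|Xu\|\,\|Yu\|\to0$. Each is Lipschitz along leaves, has $Xu,Yu\in L^2$, and vanishes within some fixed positive distance of the boundaries of the leaves.*

**Proof.** Take parameters $T\ge1$, $\epsilon>0$, $\Lambda\ge2$, and put $\kappa=\epsilon T$. Use on the leaves the norm

$$|t\mathbf x+s\mathbf y|_*=\max(|t|/T,\ |s|/\epsilon),$$

and set

$$\ell(\sigma)=\inf\{|a|_*\mid\tau_a\sigma\text{ is undefined}\}.$$

This function is $1$-Lipschitz along leaves in that norm. By Lemma A.1,

$$\lambda(\mathcal A\cap\{\ell<p\})\le Cp^2\kappa\qquad(p\ge1). \tag{A.3}$$

Let $\chi$ equal $0$ for $\ell\le2$, equal $\log(\ell/2)/\log\Lambda$ for $2\le\ell\le2\Lambda$, and equal $1$ for $\ell\ge2\Lambda$. Put

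$$f_\epsilon=\frac1\epsilon\int_0^\epsilon f\circ\tau_{s\mathbf y}\,ds\quad\text{on }\{\ell>1\},\qquad u=\chi f_\epsilon .$$

On $\{\ell>1\}$ we have $Xf_\epsilon=0$ and $Yf_\epsilon=(f\circ\tau_{\epsilon\mathbf y}-f)/\epsilon$. Let

$$\eta(\epsilon)=\sup_{0\le s\le\epsilon}\|f\circ\tau_{s\mathbf y}-f\|^2,$$

the norms being taken over the domains of the maps. Approximating $f$ by continuous functions with compact support in the interior shows that $\eta(\epsilon)\to0$ as $\epsilon\to0$.

The maps $\tau_{s\mathbf y}$, $0\le s\le\epsilon$, preserve $\lambda$ and change $\ell$ by at most one. Since $f_\epsilon^2\le f_\epsilon$, summing (A.3) over dyadic values of $p$ gives

$$\int_{2\le\ell\le2\Lambda}f_\epsilon^2\,\ell^{-2}\,d\lambda\le C\kappa\log\Lambda .$$

Consequently

$$\|Xu\|^2\le\frac{C\kappa}{T^2\log\Lambda},\qquad \|Yu\|^2\le\frac C{\epsilon^2}\Big(\frac\kappa{\log\Lambda}+\eta(\epsilon)\Big),\qquad \|u-f\|^2\le C\big(\Lambda^2\kappa+\eta(\epsilon)\big).$$

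Given $\Lambda$, take $\kappa=\Lambda^{-3}$. Choose $\epsilon\le\kappa$ with $\eta(\epsilon)\le\kappa/\log\Lambda$, and put $T=\kappa/\epsilon$. Then $\|Xu\|\,\|Yu\|\le C/\log\Lambda$. Let $\Lambda\to\infty$. $\square$

**Lemma A.4.** *For every $a\in\mathbb R^2$ we have $f\circ\tau_a=f$ almost everywhere on the domain of $\tau_a$.*

**Proof.** If $g$ and $g'$ have the regularity and support described in Lemma A.2, then

$$\langle Xg,Yg'\rangle=\langle Yg,Xg'\rangle. \tag{A.5}$$

Indeed, for small $h$, invariance of $\lambda$ gives

$$\langle g\circ\tau_{h\mathbf x}-g,\ g'\circ\tau_{h\mathbf y}-g'\rangle=\langle g\circ\tau_{-h\mathbf y}-g,\ g'\circ\tau_{-h\mathbf x}-g'\rangle,$$

where the compositions are extended by zero. Divide by $h^2$ and let $h\to0$.

For $|\rho|\le\frac12$ and any function $g$, write

$$g_\rho(q,v,B)=g\big(q,(1+\rho)v_1+(1-\rho)v_2,B\big).$$

This substitution maps leaves linearly to leaves, and its Jacobian is bounded above and below. For $u$ from Lemma A.2,

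$$(X+\rho Y)u_\rho=(Xu)_\rho,\qquad (Y+\rho X)u_\rho=(Yu)_\rho .$$

So $\varphi^\rho=(X+\rho Y)u_\rho$ and $\psi^\rho=Yu_\rho$ satisfy

$$\|\varphi^\rho\|\le C\|Xu\|,\qquad\|\psi^\rho\|\le C(\|Xu\|+\|Yu\|).$$

By (A.5),

$$(\rho-\rho')\langle\psi^\rho,\psi^{\rho'}\rangle=\langle\varphi^\rho,\psi^{\rho'}\rangle-\langle\psi^\rho,\varphi^{\rho'}\rangle .$$

Let $J\subset[-\frac12,\frac12]$ be an interval. Divide by $\rho-\rho'$, integrate over the part of $J\times J$ where $|\rho-\rho'|>h$, and let $h\to0$. By Plancherel's theorem, the truncated Hilbert transforms are uniformly bounded on square integrable functions with values in a Hilbert space. We obtain

$$\Big\|Y\int_Ju_\rho\,d\rho\Big\|^2\le C\|Xu\|\,(\|Xu\|+\|Yu\|)\longrightarrow0 .$$

On the domain of $\tau_{s\mathbf y}$ we have $\|g\circ\tau_{s\mathbf y}-g\|\le|s|\,\|Yg\|$. Hence the limit $\int_Jf_\rho\,d\rho$ is invariant under $\tau_{s\mathbf y}$. Divide by the length of $J$ and shrink $J$ to zero. Since $f_\rho\to f$ in $L^2$, the lemma follows for $a=s\mathbf y$.

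Finally, let $a=t\mathbf x+s\mathbf y$. If $\tau_a\sigma$ is defined, it equals $(\tau_{t\mathbf x/k}\,\tau_{s\mathbf y/k})^k\sigma$ for all large $k$. Each factor preserves $\lambda$ and preserves $f$ almost everywhere. $\square$

*Finishing the Proof of Proposition 4.3*

For almost every $\sigma\in\mathcal A$, the orbit with velocity $a_1v_1+a_2v_2$ is regular. By Lemma A.4, we may also assume that $\tau_{ta}\sigma\in\mathcal A$ for every rational $t$ for which this triple is defined.

Suppose that this orbit has a first incompatible collision, say at time $t_*>0$, with normal $n$. As rational $t$ increases to $t_*$, the triples $\tau_{ta}\sigma\in\mathcal A$ approach the wall with a fixed label and a fixed unscaled velocity $v_*$.

If $\langle v_*,n\rangle\ne0$, their own orbits hit this incompatible wall before any other, either forward or backward in time. This is impossible, because they are split.

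The case $\langle v_*,n\rangle=0$ is negligible. For a fixed label and a fixed $v_*$ with $P_Lv_*\ne0$, it confines the collision point to a hypersurface of the wall. The parallel lines through that hypersurface fill a null set, whose preimages under the maps $\tau_{ta}$, $t$ rational, are null.

Negative times are treated in the same way. $\square$
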